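\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\cN}{\mathcal N}
\title{Sharp exponents for discrepancy and homogenization of convex surfaces in sieve-like domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the thin obstacle problem for the $p$-Laplacian on the intersection of a uniformly convex surface $\Ga\subset\R^d$ with a periodic sieve of critical size. Homogenization was known for $p<1+\frac d4$. We show that for $C^2$ surfaces the exact range is $p\le\frac{d+1}2$, in every dimension. For smooth surfaces and $d\ge7$ the exact range is $p<1+\frac d2$. The second result comes from a discrepancy estimate with optimal exponent, which also gives the remainder $O(R^{d-2+\eta})$, for every $\eta>0$, in the lattice point problem for smooth convex bodies of positive curvature in dimensions $d\ge7$.
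\end{abstract}

\section{Introduction}

A periodic array of small holes cuts out of a curved surface a non-periodic family of patches. Karakhanyan and Str\"omqvist \cite{KS2} proved that the $p$-Laplace obstacle problem on these patches homogenizes if the surface is $C^2$ and uniformly convex and $p<1+\frac d4$. We determine how far this range extends. The answer depends on the smoothness of the surface. For the Laplacian we obtain all dimensions $d\ge3$, in place of $d\ge5$.

\subsection{Statement of the Problem}

Let $d\ge2$ and $1<p<d$, and put
\[
a=a_\e=\e^{d/(d-p+1)},\qquad T_\e=\bigcup_{k\in\Z^d}(\e k+aT),\qquad \Ga_\e=\Ga\cap T_\e .
\]
Given $f\in L^{p'}(\Om)$ and $\phi\in W^{1,p}_0(\Om)$, let $u_\e$ be the minimizer of
\[
\mathcal J(v)=\int_\Om(|\nabla v|^p+fv)\,dx
\]
among all $v\in W^{1,p}_0(\Om)$ with $v\ge\phi$ quasi-everywhere on $\Ga_\e\cap\Om$. We write $\cp$ for the $p$-capacity in $\R^d$ and assume the following.

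\begin{itemize}
\item[$(A_1)$] $\Om$ is open and bounded. $\Ga$ is a $C^2$ hypersurface, relatively closed in a neighbourhood of $\overline\Om$, whose Gauss curvature does not vanish.
\item[$(A_2)$] $T\subset B_{r_0}$ is compact, and almost every hyperplane $P$ has the property that $\cp(T\cap S_j)\to\cp(T\cap P)$ whenever $S_j\to P$ locally as $C^1$ graphs.
\end{itemize}

Condition $(A_2)$ replaces the continuity assumption of \cite{KS2}. It holds in the example given there, when $T$ is the closure of a Lipschitz domain (Lemma \ref{lip}). With $\nu(x)$ the unit normal of $\Ga$, define
\[
\mu_\e=\sum_k c_k\,\delta_{\e k},\quad c_k=\cp(\Ga\cap(\e k+aT)),\qquad
d\mu=\Big(\int_\R\cp(T\cap\{z\cdot\nu(x)=t\})\,dt\Big)d\mathcal H^{d-1}|_\Ga .
\]

\subsection{Main results}

Throughout, $n=d-1$ and $m=\min(n,6)$. For $d\ge4$ let $\alpha_d=\frac{2m}{m+6}$ and $p_d=1+\frac{d\alpha_d}{1+\alpha_d}$, that is,
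\[
\begin{array}{c|cccc}
d&4&5&6&\ge7\\\hline
\alpha_d&2/3&4/5&10/11&1\\
p_d&13/5&29/9&27/7&1+d/2
\end{array}
\]

\begin{theorem}\label{disc}
Let $d\ge4$, let $U\subset\R^n$ be a ball, and let $g\in C^\infty(\overline U)$ satisfy $c_0\le D^2g\le C_0$ with $c_0>0$. For $0\le\psi\in C_c^\infty(U)$ and $\eta>0$,
\[
\sup_I\Big|\e^n\sum_{k\in\Z^n}\psi(\e k)\Big(\mathbf 1_I\big(\e^{-1}g(\e k)\big)-|I|\Big)\Big|=O(\e^{\alpha_d-\eta}),
\]
where $I$ runs over the intervals of $\R/\Z$.
\end{theorem}

The exponent $1$ cannot be improved, as one sees from $g(x)=|x|^2$ and $1/\e\in\Z$.

\begin{corollary}\label{lattice}
Let $d\ge4$ and let $\mathcal B\subset\R^d$ be a convex body with smooth boundary of positive curvature. For every $\eta>0$,
\[
\#(R\mathcal B\cap\Z^d)=|\mathcal B|R^d+O(R^{d-1-\alpha_d+\eta}).
\]
In particular the remainder is $O(R^{d-2+\eta})$ when $d\ge7$.
\end{corollary}

\begin{theorem}\label{capthm}
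Assume $(A_1)$, $(A_2)$ and one of the following:
\begin{itemize}
\item[(i)] $1<p\le\frac{d+1}2$;
\item[(ii)] $d\ge4$, $\Ga$ is $C^\infty$ with definite second fundamental form, and $1<p<p_d$.
\end{itemize}
Then $\mu_\e\to\mu$ vaguely in a neighbourhood of $\overline\Om$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
Under the hypotheses of Theorem \ref{capthm}, $u_\e\weak u$ in $W^{1,p}_0(\Om)$, where $u$ is the minimizer in $W^{1,p}_0(\Om)$ of
\[
\mathcal J_0(v)=\mathcal J(v)+\int_{\Ga\cap\Om}(\phi-v)_+^p\,d\mu .
\]
\end{theorem}

The range in (i) is optimal for every $d$, and the range in (ii) is optimal for $d\ge7$.

\begin{theorem}\label{sharp}
Suppose that $T$ has an interior point. In each of the following cases the conclusion of Theorem \ref{main} fails for suitable $\Om$, $f$ and $\phi$.
\begin{itemize}
\item[(a)] $p>\frac{d+1}2$, and $\Ga$ is the graph of a Baire generic element of $\{g\in C^2(Q):D^2g>0\}$, where $Q\subset\R^n$ is a closed cube.
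\item[(b)] $p\ge1+\frac d2$, and $\Ga$ is a sphere about the origin of radius less than $1/(5r_0)$.
\end{itemize}
\end{theorem}

For smooth surfaces in dimensions $d\le6$ we do not determine the exact range.

The capacitary term in $\mathcal J_0$ goes back to the periodic theory \cite{CM}. Hyperplanes in a sieve were treated in \cite{LSY,KS1}. For convex surfaces, \cite{KS2} obtains the range $p<1+\frac d4$ from a discrepancy bound $O(\e^{1/3})$ for $C^2$ graphs over cubes. Cavities placed along a sphere are studied in \cite{GNP,GP}.

In the setting of Corollary \ref{lattice}, Hlawka \cite{H} obtained the exponent $d-2+\frac2{d+1}$. His method would supply the count of holes for smooth $\Ga$ and $p<\frac{d+1}2$. Improvements are due to M\"uller \cite{M} and Guo \cite{Guo}. Guo's exponent $d-2+\frac{d^2+3d+8}{d^3+d^2+5d+4}$ for $d\ge4$ is the best previous one (see the survey \cite{Sch}), and Corollary \ref{lattice} improves it for every $d\ge4$. The conjectured remainder for $d\ge5$ is $O(R^{d-2})$, which is known for ellipsoids \cite{BG,G}. We reach it for $d\ge7$ up to the factor $R^\eta$.

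The proof of Theorem \ref{disc} bounds quadratic exponential sums by heights of symplectic lattices, as in \cite{G,BGHM}. It averages these heights by combining arguments of Eskin--Margulis--Mozes \cite{EMM} and Kleinbock--Margulis \cite{KM}. The new point is the passage from quadrics to general surfaces. The cubic Taylor term of $g$ vanishes on some plane, so $g$ is essentially quadratic on long tubes around that plane. We choose the thickness of the tube by a stopping rule which depends on the arithmetic of the Hessian.

Case (i) uses Ratner's theorem on the space of affine lattices, in the manner of \cite{EM,MS}. Smith \cite{Sm} applies Ratner's theorem in a related way to rational points near hypersurfaces. Theorem \ref{sharp}(a) is in the spirit of Jarn\'\i k's curves \cite{J}.

\section{Discrepancy and exponential sums}\label{sec2}

In this section $n\ge3$ and $g$ is as in Theorem \ref{disc}. We put $R=1/\e$, $e(x)=e^{2\pi ix}$ and $A(x)=D^2g(x)$. The number $\eta>0$ is arbitrarily small, and implied constants may depend on it.

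Fix a compact set $U_0\subset U$. An \emph{$L$-bump} is a function $\psi$ supported in $RU_0$ and in a ball of radius $O(L)$, whose derivatives of each order $l$ are $O(L^{-l})$. For such $\psi$ let
\[
S_h=L^{-n}\sum_{k\in\Z^n}\psi(k)\,e(hRg(k/R)).
\]

\begin{prop}\label{sums}
Let $R^{1/2}\le L\le R$. Then
\begin{align}
|S_h|&\lesssim\Big(\frac hR+\frac R{hL^2}\Big)^{n/2}&&(1\le h\le R^{1/2}),\label{small}\\
\sum_{H\le h<2H}|S_h|&\lesssim R^\eta H\Big(\frac H{R^2}\Big)^{m/6}=R^\eta\Big(\frac H{R^{\alpha_d}}\Big)^{1+m/6}&&(R^{1/2}\le H\le R).\label{large}
\end{align}
\end{prop}

Estimate \eqref{small} is the classical one of van der Corput and Hlawka. Put $t=h/R$ and apply Poisson summation. There are $O((1+tL)^n)$ frequencies within distance $1$ of the range of the gradient of the phase. By stationary phase each contributes $O(L^{-n}t^{-n/2})$. For the other frequencies every integration by parts gains a factor $R^{-1/2}$, so their total is negligible. It remains to prove \eqref{large}.

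\subsection{Heights of lattices}

For a lattice $\Delta\subset\R^{2n}$ of covolume one, let $\hgt\Delta$ be the maximum of $|v|^{-1}$ over nonzero decomposable $v\in\bigwedge^r\Delta$, $0\le r\le2n$. By Minkowski's second theorem, $\hgt\Delta$ is comparable to $\prod\max(1,1/\lambda_i)$, where the $\lambda_i$ are the successive minima. It is also comparable to the number of points of $\Delta$ in the unit ball.

For symmetric matrices $M$ and $D\ge1$, and a scalar $K\ge1$, define
\begin{gather*}
\Delta(D,M)=\{(D^{-1}u,D(Mu-w)):u,w\in\Z^n\},\qquad
\Theta(D,M)=\Big(\frac{\hgt\Delta(D,M)}{\det D}\Big)^{1/2},\\
q(K,M)=\min_{(u,w)\in\Z^{2n}\setminus0}\max(|u|,K^2|Mu-w|).
\end{gather*}
We write $K$ also for the corresponding scalar matrix. Note that $1\le q(K,M)\le q(\lambda K,M)\le\lambda^2q(K,M)$ for $\lambda\ge1$. A perturbation of $M$ of size $O(K^{-2})$ changes $q(K,M)$ by a bounded factor. A perturbation of size $O(\|D\|^{-2})$ changes $\Theta(D,M)$ by a bounded factor.

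\begin{lemma}\label{weyl}
If $\omega$ is supported in the unit ball and has bounded $C^{n+1}$ norm, then for all $\xi,\beta\in\R^n$
\[
\Big|\sum_{k\in\Z^n}\omega(D^{-1}(k-\xi))\,e(\tfrac12Mk\cdot k+\beta\cdot k)\Big|\lesssim\det D\cdot\Theta(D,M).
\]
Moreover, $\Theta(K,M)\lesssim q(K,M)^{-n/2}$.
\end{lemma}

\begin{proof}
Expand the squared modulus, denote the difference of the two variables by $u$, and apply Poisson summation in the remaining variable. This gives the bound
\[
\det D\sum_{|D^{-1}u|\le2}\ \sum_w(1+|D(Mu-w)|)^{-n-1}\lesssim\det D\cdot\hgt\Delta(D,M).
\]

The standard symplectic form is integer valued on $\Delta(K,M)$. Hence the lattice vectors of length less than $1$ span an isotropic subspace, and at most $n$ successive minima are less than $1$. All minima are at least $q/K$, and $q\lesssim K$ by Minkowski's theorem. Thus $\hgt\Delta(K,M)\lesssim(K/q)^n$.
\end{proof}

\begin{lemma}\label{average}
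Let $A$ be symmetric with $c_0\le A\le C_0$, let $V\subset\R^n$ be a two-dimensional subspace, and let $1\le K\le\Lambda$. Let $D$ equal $\Lambda$ on $V$ and $K$ on $V^\perp$. If $I$ is an interval of length $1/(K\Lambda)$ and $t_1\in I$, then
\[
\frac1{|I|}\int_I\Theta(D,tA)\,dt\lesssim\Lambda^\eta\,\frac K\Lambda\,\Theta(K,t_1A).
\]
\end{lemma}

\begin{proof}
Put $\rho=\Lambda/K$ and $t=t_1+\tau K^{-2}$, so that $\tau\in I_0=[-1/\rho,1/\rho]$. Let $a_\rho$ act as $\rho^{-1}$ on $V\times0$, as $\rho$ on $0\times V$, and trivially on $V^\perp\times V^\perp$. Let $N(B)(x,y)=(x,y+Bx)$. Then
\[
\Delta(D,tA)=a_\rho N(\tau A)\Delta(K,t_1A),\qquad\det D=\rho^2K^n.
\]
Let $P$ be the orthogonal projection onto $V$. Since $a_\rho N(\tau(A-PAP))a_\rho^{-1}$ and its inverse are bounded, we may replace $A$ by $PAP$ in $N(\tau A)$. A bounded conjugation commuting with $a_\rho$ then replaces $PAP$ by $P$. It therefore suffices to prove, for $g_\tau=a_\rho N(\tau P)$ and every $\Delta$, that
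\begin{equation}\label{nondiv}
\frac1{|I_0|}\int_{I_0}(\hgt g_\tau\Delta)^{1/2}d\tau\lesssim\rho^\eta(\hgt\Delta)^{1/2}.
\end{equation}

The maps $g_\tau$ come from a representation of $SL_2(\R)$ consisting of two standard summands and trivial ones. Its exterior algebra is a sum of irreducible representations of highest weights $l\le2$. Realize such a summand on the polynomials $\pi(Y)$ of degree at most $l$. Then $g_\tau\pi(Y)=\rho^l\pi(\tau+Y/\rho^2)$.

For $v\in\bigwedge^r\R^{2n}$ and an interval $I'$ put $\|v\|_{I'}=\sup_{I'}|g_\tau v|$. The formula shows three things: $g_\tau v$ is a polynomial in $\tau$ of degree at most $2$; $\|v\|_{I_0}\gtrsim|v|$; and $|g_\tau v|$ varies by a bounded factor on intervals of length $\rho^{-2}$.

Take an interval $I'$ and divide it into $E\ge2$ equal parts $I''$. Factoring a coordinate of $g_\tau v$ of largest supremum, we find a set $Z\subset I'$ of at most two points such that
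\begin{equation}\label{remez}
|g_\tau v|\gtrsim\|v\|_{I'}\big(\operatorname{dist}(\tau,Z)/|I'|\big)^2\qquad(\tau\in I').
\end{equation}
Consequently
\begin{equation}\label{onev}
\|v\|_{I''}\gtrsim E^{-2}\|v\|_{I'},\qquad\frac1E\sum_{I''}\|v\|_{I''}^{-1/2}\lesssim(\log E)\,\|v\|_{I'}^{-1/2}.
\end{equation}

Let $\hgt_r(I')$ be the maximum of $\|v\|_{I'}^{-1}$ over nonzero decomposable $v\in\bigwedge^r\Delta$, and let $v$ attain it. Let $v'\ne\pm v$ be another primitive decomposable element of degree $r$. The intersection and the sum of the two subspaces are represented by primitive elements $v_-$ and $v_+$ of degrees $r-i$ and $r+i$, with $i\ge1$. Covolume is submodular \cite[Lemma 5.6]{EMM}, so $|g_\tau v_-||g_\tau v_+|\le|g_\tau v||g_\tau v'|$. By \eqref{remez} there is a $\tau\in I'$ at which both factors on the left are comparable to their suprema. Hence
\[
\|v'\|_{I'}^2\ge\|v\|_{I'}\|v'\|_{I'}\gtrsim\big(\hgt_{r-i}(I')\hgt_{r+i}(I')\big)^{-1}.
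\]
Together with \eqref{onev} this yields
\[
\frac1E\sum_{I''}\hgt_r(I'')^{1/2}\lesssim(\log E)\hgt_r(I')^{1/2}+E\max_{i\ge1}\big(\hgt_{r-i}(I')\hgt_{r+i}(I')\big)^{1/4},
\]
where the last term is absent for $r=0$ and $r=2n$.

Put $F(I')=\sum_rE^{-r(2n-r)}\hgt_r(I')^{1/2}$. The exponent $r(2n-r)$ exceeds the mean of its values at $r\pm i$ by $i^2\ge1$. So the mean of $F(I'')$ is at most $C(\log E)F(I')$, with $C$ independent of $E$. Fix $E$ with $C\log E\le E^\eta$. Iterating from $I_0$ until the intervals are shorter than $\rho^{-2}$ gives \eqref{nondiv}.
\end{proof}

\subsection{A stopping rule}

Fix integers $0\le j_0\le J$. For $j_0\le j\le J$ put $j^+=\lfloor(3J+j)/4\rfloor$, so that $j\le j^+\le J$. Given $\cN\subset\{j_0+1,\dots,J\}$, define $y_{j_0}=j_0$ and
\[
b_j=j_0+\#\{i\in\cN:i\le j\},\qquad
y_j=\max\Big(y_{j-1},\ \max_{i\in\cN,\,i\le j}\min\big(i,\;y_{i-1}+2(j-i+1)\big)\Big).
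\]
Below, $\cN$ will be the set of non-resonant scales. Then $b_j$ controls the number of frequencies $h$ to be considered, and $y_j$ controls the cancellation in each sum.

\begin{lemma}\label{stop}
We have $b_j\le y_j\le j$ for all $j$, and there is a $j\in[j_0,J]$ with $j+2b_{j^+}\le3y_j$.
\end{lemma}

\begin{proof}
Clearly $y_j\le j$, and therefore $y_j\ge y_{j-1}+1$ when $j\in\cN$. So $y_j-b_j$ is nonnegative and nondecreasing. It follows that $z_j=3y_j-2b_j$ is nondecreasing and at least $b_j$.

Since $z_{j_0}=j_0$, there is a largest $j\le J$ with $z_j\ge j$. It suffices to show that $\cN$ does not meet $(j,j^+]$. Suppose that $s+1\in\cN$ with $j\le s<j^+$. Let $l$ be the least positive integer with $3l\ge s-z_s$. Since $z_s\ge\max(j,b_s)$,
\[
3l\le3+\min(s-j,\;s-b_s).
\]
In particular $3(s+l)\le4s+3-j<4j^+-j\le3J$. We also have $y_{s+l}\ge\min(s+1,y_s+2l)$ and $b_{s+l}\le b_s+l$. Therefore
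\[
z_{s+l}\ge\min(3s+3-2b_s-2l,\;z_s+4l)\ge s+l,
\]
which contradicts the maximality of $j$.
\end{proof}

\subsection{Proof of Proposition \ref{sums}}

\begin{proof}[Proof of \eqref{large}]
Put $t_0=H/R$ and $X=R/t_0$, so that $R\le X\le R^{3/2}$. Fix a large integer $J$, on which constants may depend, and let $\lambda=X^{1/(3J)}$. Let $j_0$ be the least integer with $\lambda^{j_0}\ge1/t_0$. Since $R^{1/2}\le H\le R$, we have $0\le j_0\le J$.

\medskip\noindent$\mathbf{1^\circ}$ \emph{Decomposition.}
For $j_0<i\le J$, call a symmetric matrix $M$ \emph{$(i,C)$-resonant} if there are $u,w\in\Z^n$ with
\[
0<|u|\le\lambda^{i-1},\qquad|Mu-w|\le C\lambda^{-2i}|u|.
\]
By mollification we obtain smooth functions $0\le\chi_i(M)\le1$ with $l$-th derivatives $O(\lambda^{2il})$, which equal $1$ if $M$ is $(i,1)$-resonant and vanish unless $M$ is $(i,2)$-resonant.

For $n\ge4$ let $j(\cN)$ be the least index given by Lemma \ref{stop}. For $n=3$ let $j(\cN)=J$. Whether $j(\cN)=j$ depends only on $\cN\cap(j_0,j^+]$. Expanding $\prod_i(\chi_i+(1-\chi_i))$ and grouping terms, we therefore write $1$ as a sum of $O(1)$ functions of the form
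\[
\chi=\prod_{i\le j^+,\ i\in\cN}(1-\chi_i)\prod_{i\le j^+,\ i\notin\cN}\chi_i,\qquad j=j(\cN).
\]
In both cases Lemma \ref{stop} gives
\begin{equation}\label{budget}
j+2b_{j^+}-\tfrac m2y_j\le(3-\tfrac m2)J .
\end{equation}
Fix one such $\chi$, and put $K=\lambda^j$ and $\Lambda=(X/K)^{1/2}$. Then
\begin{equation}\label{scales}
1\le K\le\Lambda\le R^{1/2},\qquad\lambda^{-2}K\Lambda\le\lambda^{2j^+}\le K\Lambda=X/\Lambda .
\end{equation}
An $L$-bump is a sum of $O((L/\Lambda)^n)$ $\Lambda$-bumps. So it suffices to estimate $\sum_{H\le h<2H}|S(h/R)|$, where
\[
S(t)=\Lambda^{-n}\sum_k\psi(k)\,\chi(tA(k/R))\,e(tR^2g(k/R))
\]
and $\psi$ is a $\Lambda$-bump.

Fix a point $Rx_0$ in the support of $\psi$. Let $\mathcal E$ be the set of $t\in[t_0,2t_0]$ for which $\psi\,\chi(tA(\cdot/R))$ is not identically zero. Suppose that $t\in\mathcal E$ and $|x-x_0|\lesssim\Lambda/R$. By \eqref{scales}, there is then a matrix $M=tA(x_t)$ with
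\begin{equation}\label{near}
\chi(M)\ne0,\qquad\|tA(x)-M\|\lesssim\Lambda/X\le\lambda^{-2j^+}.
\end{equation}

\medskip\noindent$\mathbf{2^\circ}$ \emph{The set $\mathcal E$ is covered by $O(t_0\lambda^{2b_{j^+}})$ intervals of length $\lambda^{-2j^+}$.}
Start with $O(t_0\lambda^{2j_0})$ intervals of length $\lambda^{-2j_0}$, and refine successively to length $\lambda^{-2i}$ for $j_0<i\le j^+$. A step with $i\in\cN$ multiplies the number of intervals by $O(\lambda^2)$. We claim that a step with $i\notin\cN$ multiplies it by $O(1)$.

Write $A=A(x_0)$. By \eqref{near}, $tA$ is $(i,C)$-resonant for all $t\in\mathcal E$. Let $t,t'\in\mathcal E$ lie in one interval of length $c\lambda^{-2(i-1)}$, and let $(u,w)$ and $(u',w')$ be the corresponding pairs. Then
\[
u'\cdot w-u\cdot w'=(t-t')Au\cdot u'+O(\lambda^{-2i}|u||u'|).
\]
If $c$ is small and $R$ is large, this integer has modulus less than $1$, and so it vanishes. Thus $|t-t'|\,|Au\cdot u'|\lesssim\lambda^{-2i}|u||u'|$.

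Suppose the interval contained $n+1$ points of $\mathcal E$ separated by a large multiple of $\lambda^{-2i}$. The Gram matrix, with respect to $A$, of the corresponding $n+1$ unit vectors $u/|u|\in\R^n$ would be strictly diagonally dominant, hence invertible. This is impossible, and the claim follows.

\medskip\noindent$\mathbf{3^\circ}$ \emph{If $t\in\mathcal E$ and $|x-x_0|\lesssim\Lambda/R$, then $q(K,tA(x))\gtrsim\lambda^{y_j-3}$.}
By \eqref{near} we may replace $tA(x)$ by $M$. Put $q_l=q(\lambda^l,M)$. Since $q_j\ge\lambda^{-2}q_{j+1}$, it is enough to prove by induction that $q_{l+1}\gtrsim\lambda^{y_l-1}$ for $j_0\le l\le j$.

If $0<|u|\le c/t_0$, then $c_0t_0\le|Mu|\le\frac12$, and so $|Mu-w|\ge c_0t_0$ for all $w$. Hence $q_{j_0+1}\ge q(1/t_0,M)\gtrsim1/t_0\ge\lambda^{j_0-1}$, which is the case $l=j_0$.

Now let $i\in\cN$ with $i\le l$. Then $M$ is not $(i,1)$-resonant. So every pair with $0<|u|\le\lambda^{i-1}$ has $\lambda^{2i}|Mu-w|>|u|$, and therefore $\lambda^{2i}|Mu-w|\ge q_i$. It follows that
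\[
q_{l+1}\ge\min\big(\lambda^{i-1},\lambda^{2(l+1-i)}q_i\big)\gtrsim\lambda^{\min(i,\;y_{i-1}+2(l-i+1))-1}.
\]
Since also $q_{l+1}\ge q_l$, the induction is complete.

\medskip\noindent$\mathbf{4^\circ}$ \emph{Tubes.}
Every smooth real cubic surface in $\mathbb P^3$ contains a real line (Schl\"afli; see \cite{Se}). By compactness of the Grassmannian, every real cubic form in at least four variables therefore vanishes on a two-dimensional subspace. For $n\ge4$ let $V$ be such a subspace for $D^3g(x_0)$. For $n=3$ we have $K=\Lambda$, and $V$ may be arbitrary.

Let $D$ be as in Lemma \ref{average}. Take $\omega\in C_c^\infty(B_1)$ with integral $1$, and insert into $S(t)$ the identity
\[
1=(\det D)^{-1}\int\omega(D^{-1}(k-\xi))\,d\xi .
\]
Only $|\xi-Rx_0|\lesssim\Lambda$ contributes. Write $k=\xi+Dz$ with $|z|\le1$, and expand the phase $tR^2g(k/R)$ about $\xi$ to second order. We claim that the remainder has bounded derivatives of every order in $z$.
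\begin{itemize}
\item Cubic terms involving a direction of $V^\perp$ have coefficients $O(t\Lambda^2K/R)=O(1)$. For $n=3$ this bound applies to all cubic terms.
\item Cubic terms involving only $V$ have coefficients $O(t\Lambda^4/R^2)=O(1)$, since $D^3g(\xi/R)=D^3g(x_0)+O(\Lambda/R)$.
\item Derivatives of order $l\ge4$ are $O(t\Lambda^lR^{2-l})=O(1)$.
\end{itemize}
By \eqref{scales}, the factors $\psi(k)$ and $\chi(tA(k/R))$ also have bounded derivatives in $z$. We absorb all of these into the amplitude, and Lemma \ref{weyl} gives
\[
|S(t)|\lesssim\mathbf 1_{\mathcal E}(t)\,\Lambda^{-n}\int_{|\xi-Rx_0|\lesssim\Lambda}\Theta(D,tA(\xi/R))\,d\xi .
\]

Fix $\xi$. The integrand varies by a bounded factor when $t$ moves by $1/R\le\Lambda^{-2}$. Let $I$ be an interval of length $1/(K\Lambda)$ containing a point $t_1\in\mathcal E$. Lemmas \ref{weyl} and \ref{average}, together with $3^\circ$ and $q\ge1$, give
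\[
\sum_{h/R\in I}\Theta\big(D,\tfrac hRA(\xi/R)\big)\lesssim\frac R{K\Lambda}\cdot R^\eta\frac K\Lambda\,q\big(K,t_1A(\xi/R)\big)^{-m/2}\lesssim R^\eta\,t_0\,\lambda^{j-\frac m2y_j+9}.
\]
By $2^\circ$ and \eqref{scales}, $O(t_0\lambda^{2b_{j^+}+2})$ such intervals cover $\mathcal E$. So \eqref{budget} implies
\[
\sum_{H\le h<2H}|S(h/R)|\lesssim R^\eta\lambda^{11}t_0^2X^{1-m/6}=R^\eta\lambda^{11}H\,(H/R^2)^{m/6}.
\]
Finally $\lambda^{11}\le R^{11/(2J)}$, and $J$ may be taken as large as we wish.
\end{proof}

\subsection{Proof of Theorem \ref{disc} and Corollary \ref{lattice}}

\begin{proof}[Proof of Theorem \ref{disc}]
Take $L=R$ and the bump $\psi(\cdot/R)$. The Erd\H os--Tur\'an inequality \cite{KN}, which is valid for any positive measure on $\R/\Z$, bounds the discrepancy by a constant times
\[
R^{-\alpha_d}+\sum_{1\le h\le R^{\alpha_d}}|S_h|/h .
\]
By \eqref{small}, the terms with $h\le R^{1/2}$ contribute $O(R^{-n/4})$, and $n/4\ge\alpha_d$. By \eqref{large}, the others contribute $O(R^{\eta-\alpha_d})$.
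\end{proof}

\begin{proof}[Proof of Corollary \ref{lattice}]
By a smooth partition of unity it suffices to evaluate $\sum_{k\in R\mathcal B}\varphi(k/R)$ for $\varphi\ge0$ with small support. If the support misses $\partial\mathcal B$, Poisson summation gives an error $O(1)$.

Otherwise we permute and reflect coordinates so that $\mathcal B=\{x_d\ge g(x')\}$ near the support. The Euler--Maclaurin formula gives
\[
\sum_{k_d\ge Rg(x')}\varphi(x',k_d/R)=R\int_{g(x')}^\infty\varphi\,dx_d+\beta(Rg(x'))\,\varphi(x',g(x'))+O(1/R),
\]
where $\beta(w)=\frac12+w-\lceil w\rceil$. Sum over $x'\in R^{-1}\Z^n$. The first and third terms give $R^d\int_{\mathcal B}\varphi+O(R^{d-2})$. The function $\beta$ is periodic, of mean zero and of bounded variation. So Theorem \ref{disc} and integration by parts bound the sum of the second terms by $O(R^{n-\alpha_d+\eta})$.
\end{proof}

\section{Distribution of the holes}

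After permuting coordinates, $\Ga$ is locally a graph $x_d=g(x')$ over a ball $U$, where $g\in C^2(\overline U)$ and $A=D^2g$ is invertible. Put
\[
\delta=\frac a\e=R^{-\alpha},\qquad\alpha=\frac{p-1}{d-p+1},\qquad s_k=\frac{Rg(k'/R)-k_d}\delta\quad\text{for }k=(k',k_d).
\]
Then $a^{d-p}=\e^n/\delta$. The condition $p\le\frac{d+1}2$ means $\alpha\le\frac n{n+2}$, and $p<p_d$ means $\alpha<\alpha_d$. The hole $\e k+aT$ can meet the graph only if $|s_k|\le s_0$, for a constant $s_0$.

\begin{prop}\label{holes}
Assume (i) or (ii) of Theorem \ref{capthm}, and let $U_0\subset U$ be compact.
\begin{itemize}
\item[$\bf H1$] For $\varphi\in C_c(U\times\R)$ we have $\e^n\delta^{-1}\sum_k\varphi(\e k',s_k)\to\int\varphi\,dx\,ds$.
\item[$\bf H2$] There are $\sigma>0$ and $L=L_\e\ge1$, with $L^n\le R^{p-1-\sigma}$, such that the following holds. Tile $\R^n$ by cubes $Q$ of side $L$, and let $N(Q)$ be the number of $k$ with $k'\in Q\cap RU_0$ and $|s_k|\le s_0$. Then
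\[
\lim_{\kappa\to\infty}\limsup_{\e\to0}\ \e^n\delta^{-1}\sum_{Q:\,N(Q)>\kappa L^n\delta}N(Q)=0 .
\]
\end{itemize}
\end{prop}

\begin{proof}[Proof in case (ii)]
In view of case (i), proved below, we may assume $p>\frac{d+1}2$. Changing the sign of $g$ if necessary, we may also assume $A>0$. For an $L$-bump $\psi$ and $\chi\in C_c^\infty(\R)$, Poisson summation in $k_d$ gives
\[
\frac1{L^n\delta}\sum_k\psi(k')\chi(s_k)=\sum_{h\in\Z}\hat\chi(\delta h)S_h .
\]
Choose $\alpha'$ with $\alpha<\alpha'<\alpha_d$. The terms with $|h|>R^{\alpha'}$ are negligible. If $R^{1/2+\gamma}\le L\le R$ with $\gamma>0$, then Proposition \ref{sums} gives
\[
\sum_{1\le h\le R^{\alpha'}}|S_h|\lesssim R^{1/2-n/4}+R^{-n\gamma}+R^{\eta+\alpha'-\alpha_d}\to0 .
\]
Taking $L=R$ proves $\bf H1$. Taking $L=R^{1/2+\gamma}$ shows that $N(Q)\lesssim L^n\delta$ for all $Q$. Since $p-1>n/2$, this proves $\bf H2$ if $\gamma$ is small.
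\end{proof}

For case (i), let $\mathcal X$ and $\mathcal Y$ be the spaces of linear and of affine lattices of covolume one in $\R^d$, with their invariant probability measures $m_{\mathcal X}$ and $m_{\mathcal Y}$. We use two known results.
\begin{itemize}
\item \emph{Expanding horospheres} \cite[Section 5]{MS}. If $\theta\in\R^n$ has an absolutely continuous law, then the law of $\Delta_L(\theta)=\{(k'/L,\,L^n(k_d-\theta\cdot k')):k\in\Z^d\}$ tends to $m_{\mathcal X}$ as $L\to\infty$.
\item \emph{Ratner's theorem} \cite{R}. A probability measure on $\mathcal Y$ that is invariant and ergodic under a one-parameter unipotent subgroup of $SL_d(\R)\ltimes\R^d$ is the invariant measure on a closed orbit of a closed connected group containing that subgroup.
\end{itemize}

\begin{proof}[Proof in case (i)]
Put $L=\delta^{-1/n}$. Then $L^n=R^\alpha$ with $\alpha<p-1$. Also $L^2/(R\delta)\to\tau$, where $\tau=1$ if $p=\frac{d+1}2$ and $\tau=0$ otherwise. For $x$ in a ball $U'\Subset U$ containing $U_0$ in its interior, define
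\[
\Phi_x(y)=\Big(\frac{y'-Rx}L,\ \frac{y_d-Rg(x)-\nabla g(x)\cdot(y'-Rx)}\delta\Big),\qquad\mathcal L_\e(x)=\Phi_x(\Z^d)\in\mathcal Y .
\]
The linear part of $\mathcal L_\e(x)$ is $\Delta_L(\nabla g(x))$. Taylor's formula gives, uniformly in $x$ and for bounded $z'$ and $v$,
\begin{gather}
s_k=\tfrac\tau2A(x)z'\cdot z'-z_d+o(1)\quad\text{if }z=\Phi_x(k),\label{sk}\\
\Phi_{x+\e Lv}\circ\Phi_x^{-1}\to\mathbf u_x(v),\qquad\mathbf u_x(v)z=\big(z'-v,\ z_d-\tau A(x)v\cdot z'+\tfrac\tau2A(x)v\cdot v\big).\label{flow}
\end{gather}

\medskip\noindent$\mathbf{1^\circ}$ \emph{The image of $dx$ under $x\mapsto(x,\mathcal L_\e(x))$ tends to $dx\otimes m_{\mathcal Y}$.}
The map $\nabla g$ is a local diffeomorphism. By the result on horospheres, the projections of these measures to $U'\times\mathcal X$ tend to $dx\otimes m_{\mathcal X}$. The fibres of $\mathcal Y\to\mathcal X$ are compact tori, so no mass escapes. Hence every limit has the form $dx\otimes\nu_x$, where $\nu_x$ projects to $m_{\mathcal X}$.

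Since $\e L\to0$, \eqref{flow} and the translation invariance of $dx$ show that, for almost every $x$, the measure $\nu_x$ is invariant under the unipotent flow $s\mapsto\mathbf u_x(se_1)$.

If $\tau=0$, this flow is a translation. It is uniquely ergodic on $\R^d/\Delta$ for almost every $\Delta$, so $\nu_x=m_{\mathcal Y}$.

If $\tau=1$, its linear part is a nontrivial unipotent flow, which is ergodic on $\mathcal X$ by Moore's theorem. Thus almost every ergodic component of $\nu_x$ projects to $m_{\mathcal X}$. The Lie algebra $\mathfrak h$ of the group given by Ratner's theorem therefore maps onto $\mathfrak{sl}_d$. By irreducibility, $\mathfrak h\cap\R^d$ is $0$ or $\R^d$. In the first case the group fixes a point of $\R^d$, by Whitehead's lemma. This is impossible, because $\mathbf u_x(e_1)$ has no fixed point. So the group is all of $SL_d(\R)\ltimes\R^d$, and again $\nu_x=m_{\mathcal Y}$.

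\medskip\noindent$\mathbf{2^\circ}$ \emph{For a ball $B$ about the origin, the functions $W_\e(x)=\#(\mathcal L_\e(x)\cap B)$ are uniformly integrable as $\e\to0$.}
Take $G\in C_c(\R^d)$ with $G\ge\mathbf 1_{2B}$, and put $\widetilde G(\Delta)=\sum_{z\in\Delta}G(z)$. Then $W_\e(x)\le\widetilde G(\Delta_L(\nabla g(x)))$. For large $L$,
\[
\int_{[0,1]^n}\widetilde G(\Delta_L(\theta))\,d\theta=G(0)+L^{-n}\sum_{k'\ne0}\int G(k'/L,s)\,ds\to G(0)+\int G .
\]
By Siegel's mean value formula this limit equals $\int\widetilde G\,dm_{\mathcal X}$. For nonnegative functions, convergence in law together with convergence of the means implies uniform integrability. The claim follows, because $\Delta_L(\theta)$ is $\Z^n$-periodic in $\theta$, and the image of $dx$ under $\nabla g$ has a bounded, compactly supported density.

\medskip\noindent$\mathbf{3^\circ}$ \emph{Conclusion.}
If $B$ is large, \eqref{sk} gives $N(Q)\le W_\e(x)$ whenever $Rx\in Q$. Since $L^n\delta=1$, $\bf H2$ follows from $2^\circ$.

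For $\bf H1$, choose $U'$ containing the projection of the support of $\varphi$ in its interior, and take $\omega\in C_c(\R^n)$ with integral $1$. Put
\[
F_x(z)=\omega(z')\,\varphi\big(x,\tfrac\tau2A(x)z'\cdot z'-z_d\big).
\]
We have $\int\omega((k'-Rx)/L)\,dx=\e^n/\delta$. By \eqref{sk} and $2^\circ$,
\[
\e^n\delta^{-1}\sum_k\varphi(\e k',s_k)=\int_{U'}\sum_{z\in\mathcal L_\e(x)}F_x(z)\,dx+o(1).
\]
The $m_{\mathcal Y}$-mean of $\sum_{z\in\mathcal L}F_x(z)$ is $\int F_x$. By $1^\circ$ and $2^\circ$, the right side therefore tends to $\iint F_x\,dz\,dx=\int\varphi$.
\end{proof}

\section{Capacity and the proof of Theorem \ref{capthm}}

We use the standard properties of capacity from \cite[Chapter 2]{HKM}.

\begin{lemma}\label{lip}
The closure $T$ of a bounded Lipschitz domain $G$ satisfies $(A_2)$.
\end{lemma}

\begin{proof}
Let $S_j\to P$. Outer regularity gives $\limsup\cp(T\cap S_j)\le\cp(T\cap P)$. Every compact subset of $G\cap P$ is carried into $T\cap S_j$, for large $j$, by maps of $\R^d$ whose bi-Lipschitz constants tend to $1$. Hence $\liminf\cp(T\cap S_j)\ge\cp(G\cap P)$.

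It remains to show, for a family of parallel hyperplanes $P_t$, that $\cp(G\cap P_t)=\cp(T\cap P_t)$ for almost every $t$. The set function $c(E)=\int\cp(E\cap P_t)\,dt$ is monotone and translation invariant. Cover $T$ by finitely many open sets $O_i$ such that every compact subset of $T\cap O_i$ has a translate in $G\cap O_i$. Exhaustion by compact sets gives $c(T\cap O_i)\le c(G\cap O_i)$. So, for almost every $t$, the slices of $T\cap O_i$ and of $G\cap O_i$ have equal capacity for every $i$. Now use strong subadditivity in the form
\[
\cp\bigcup E_i-\cp\bigcup E_i'\le\sum(\cp E_i-\cp E_i'),\qquad E_i'\subset E_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{capthm}]
The statement is local, so we work on one graph. By scaling, $c_k=\e^n\delta^{-1}F_\e(\e k',s_k)$, where
\[
F_\e(x,s)=\cp\big(T\cap\{z_d=s+a^{-1}(g(x+az')-g(x))\}\big).
\]
These functions are uniformly bounded and vanish for $|s|>s_0$. Put $F(x,s)=\cp(T\cap\{z_d=s+\nabla g(x)\cdot z'\})$.

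Since $\nabla g$ is a local diffeomorphism, $(A_2)$ shows the following for almost every $(x,s)$: if $(x_\e,s_\e)\to(x,s)$, then $F_\e(x_\e,s_\e)\to F(x,s)$. This is the hypothesis of the extended continuous mapping theorem \cite[Theorem 5.5]{B}. Applying that theorem to the measures in $\bf H1$, we get, for continuous $\varphi$ supported near the graph,
\[
\int\varphi\,d\mu_\e\to\iint\varphi(x,g(x))F(x,s)\,ds\,dx .
\]
The substitution $s=t\sqrt{1+|\nabla g(x)|^2}$ identifies the right side with $\int\varphi\,d\mu$.
\end{proof}

\section{Correctors and the proof of Theorem \ref{main}}

Extend all functions by zero outside $\Om$, and consider only those holes that lie in a fixed small neighbourhood of $\overline\Om$. Let $Q_k=\e k+[-\frac\e2,\frac\e2)^d$, and let $N_\e$ be the union of the cells $Q_k$ with $c_k>0$. Then $|N_\e|\to0$. Denote by $M_r\zeta(x)$ the mean of $\zeta$ over the cube of side $r$ centred at $x$.

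\begin{lemma}\label{cell}
The following hold uniformly in $k$ as $\e\to0$.
\begin{itemize}
\item[(a)] There is a $w_k\in W^{1,p}_0(Q_k)$ with $0\le w_k\le1$, $w_k=1$ q.e.\ on $\Ga_\e\cap Q_k$, and $\int|\nabla w_k|^p\le(1+o(1))c_k$.
\item[(b)] If $\zeta\in W^{1,p}(Q_k)$ vanishes q.e.\ on $\Ga_\e\cap Q_k$, then $c_k|M_\e\zeta(\e k)|^p\le(1+o(1))\int_{Q_k}|\nabla\zeta|^p$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that the cell is a cube $Q$ of side $\rho=\e/a\to\infty$ and the patch is a compact set $E\subset B_{r_0}$.

(a) By comparison, the capacitary potential $w$ of $E$ is at most $(r_0/|z|)^{(d-p)/(p-1)}$. Take $(w-\gamma)_+/(1-\gamma)$ with $\gamma=(4r_0/\rho)^{(d-p)/(p-1)}$.

(b) We select a good annulus, as in \cite{AB}. Let $\mathcal D=\int_Q|\nabla\zeta|^p$. Some annulus $B_{2r}\setminus B_r$ with $\sqrt\rho\le r\le\rho/4$ carries energy $O(\mathcal D/\log\rho)$. Let $\zeta_r$ be the mean of $\zeta$ on it, and cut off $\zeta_r-\zeta$ across this annulus. Poincar\'e's inequality gives $\cp(E)|\zeta_r|^p\le(1+o(1))\mathcal D$. By the Sobolev--Poincar\'e inequality, $\zeta_r$ differs from the mean of $\zeta$ over $Q$ by $O(r^{1-d/p}\mathcal D^{1/p})=o(\mathcal D^{1/p})$. Since $\cp E$ is bounded, (b) follows.
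\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\phi$ is admissible, so $(u_\e)$ is bounded in $W^{1,p}_0(\Om)$. Let $u$ be a weak limit along a subsequence. As $\mathcal J_0$ is strictly convex, it suffices to prove
\[
\mathcal J_0(u)\le\liminf\mathcal J(u_\e),\qquad\limsup\mathcal J(u_\e)\le\inf\mathcal J_0 .
\]

\medskip\noindent$\mathbf{1^\circ}$ \emph{Upper bound.}
Let $v=\phi-\zeta$ with $\zeta\in C_c^\infty(\Om)$, and put $w_\e=\sum_k(\sup_{Q_k}\zeta_+)\,w_k$. For small $\e$ the function $v+w_\e$ is admissible. The corrector $w_\e$ is bounded and vanishes outside $N_\e$. By Lemma \ref{cell}(a) and Theorem \ref{capthm}, $\limsup\int|\nabla w_\e|^p\le\int\zeta_+^p\,d\mu$. Since $\|\nabla v\|_{L^p(N_\e)}\to0$, we obtain
\begin{equation}\label{upper}
\limsup\mathcal J(u_\e)\le\mathcal J(v)+\int(\phi-v)_+^p\,d\mu .
\end{equation}
Such functions $v$ are dense, and $\mathcal J_0$ is continuous by the trace theorem. This proves the upper bound.

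\medskip\noindent$\mathbf{2^\circ}$ \emph{Lower bound.}
Fix $b>0$, and put $\zeta_\e=\min((\phi-u_\e)_+,b)$ and $\zeta=\min((\phi-u)_+,b)$. Then $\zeta_\e\weak\zeta$, and $\zeta_\e=0$ q.e.\ on $\Ga_\e$. We have $\mathbf 1_{\Om\setminus N_\e}\nabla u_\e\weak\nabla u$ and $\|\nabla\phi\|_{L^p(N_\e)}\to0$. Hence Lemma \ref{cell}(b) gives
\[
\liminf\mathcal J(u_\e)\ge\mathcal J(u)+\liminf\int_{N_\e}|\nabla\zeta_\e|^p\ge\mathcal J(u)+\liminf\int(M_\e\zeta_\e)^p\,d\mu_\e .
\]
It is enough to show that the last term is at least $\int\zeta^p\,d\mu$, and then to let $b\to\infty$.

Let $\gamma>0$. Cover the relevant part of $\Ga$ by finitely many graphs. On each of them, discard the holes over the cubes with $N(Q)>\kappa L^n\delta$. By $\bf H2$ we can choose $\kappa$ so that, for small $\e$, the remaining measure $\mu'_\e$ differs from $\mu_\e$ by mass at most $\gamma$. Each remaining cube carries mass $O(\kappa(L\e)^n)$, and $(L\e)^n\le\e^{d-p+\sigma}$. So every cube of side $r\in[\e,1]$ has $\mu'_\e$-measure at most
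\[
C\kappa\max(r,L\e)^n\le C\kappa\,r^{d-p+\sigma}.
\]
For $r/2\le r'\le r$, Poincar\'e's inequality bounds $|M_r\zeta_\e-M_{r'}\zeta_\e|^p(x)$ by $Cr^{p-d}$ times the energy of $\zeta_\e$ in the cube of side $r$ centred at $x$. Integrate against $\mu_\e'$, use Fubini's theorem, and sum over dyadic scales. This gives
\[
\|M_r\zeta_\e-M_\e\zeta_\e\|_{L^p(\mu'_\e)}\le C_\kappa r^{\sigma/p}\|\nabla\zeta_\e\|_{L^p}.
\]
For fixed $r$, the functions $M_r\zeta_\e$ converge uniformly to the continuous function $M_r\zeta\le b$. By Theorem \ref{capthm},
\[
\liminf\|M_\e\zeta_\e\|_{L^p(\mu_\e)}\ge\Big(\int(M_r\zeta)^p\,d\mu-b^p\gamma\Big)_+^{1/p}-C'_\kappa r^{\sigma/p}.
\]
Finally, $M_r\zeta\to\zeta$ quasi-everywhere, and hence $\mu$-almost everywhere. Let $r\to0$ and then $\gamma\to0$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\begin{proof}
In each case we find a sequence $\e_j\to0$ along which $\mu_{\e_j}\to0$ near $\overline\Om$. This suffices. Indeed, let $\Om$ meet $\Ga$, let $f=0$, and let $0\le\phi\in C_c^\infty(\Om)$ be positive somewhere on $\Ga$. The proof of \eqref{upper}, with $\mu=0$ and $v=0$, gives $u_{\e_j}\to0$. On the other hand $\int\phi^p\,d\mu>0$, because $T$ has an interior point. So $\mathcal J_0(t\phi)<\mathcal J_0(0)$ for small $t>0$, and $0$ is not the minimizer of $\mathcal J_0$.

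\medskip\noindent(a) Take $\Om$ with closure in $\operatorname{int}Q\times\R$. Write $\|\cdot\|$ for the distance to $\Z$, and let
\[
N_j(g,\e)=\#\{k'\in\Z^n\cap RQ:\|Rg(k'/R)\|\le j\delta\}.
\]
The set $\mathcal G_j$ of those $g$ with $N_j(g,\e)<R^n\delta/j$ for some $\e<1/j$ is open. If $g\in\bigcap_j\mathcal G_j$, the corresponding $\e_j$ satisfy $\mu_{\e_j}(Q\times\R)=O(1/j)$. By Baire's theorem it remains to show that $\mathcal G_j$ is dense.

Fix $g_0$ and $\gamma>0$, and put $\ell=R^{1/(n+2)}$. Since $\alpha>\frac n{n+2}$, we have $\ell^n\delta\to0$ and $R\delta/\ell^2\to0$. Let $g_1=g_0+\theta\cdot x+\e\xi$, where $\theta\in[0,\gamma]^n$ and $\xi\in[0,1]$ are uniform and independent.

Call $k'$ \emph{close} if $\|Rg_1(k'/R)\|\le4j\delta$. Two given distinct points are both close with probability $O_{j,\gamma}(\delta^2)$. So, for some choice of $(\theta,\xi)$, only $O(R^n\ell^n\delta^2)=o(R^n\delta)$ close points have another close point within distance $\ell$. Call the other close points \emph{isolated}.

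Fix $\omega\in C_c^\infty(B_{1/2})$ with $0\le\omega\le1=\omega(0)$. For each isolated $k'$ with $\|Rg_1(k'/R)\|\le j\delta$, add $3j\delta\,\omega((y-k')/\ell)$ to $Rg_1(y/R)$. These bumps have disjoint supports. The resulting function $g$ therefore satisfies $\|g-g_1\|_{C^2}=O(jR\delta/\ell^2)=o(1)$.

For small $\e$, no isolated point is counted in $N_j(g,\e)$. A point that was not close is not counted either, since its value has moved by at most $3j\delta$. Thus $N_j(g,\e)=o(R^n\delta)$, and $g\in\mathcal G_j$. As $\gamma$ is arbitrary, $\mathcal G_j$ is dense.

\medskip\noindent(b) Here $a\le\e^2$. Let $r$ be the radius of the sphere, and choose $\e=\e_j$ with $(r/\e)^2=j+\frac12$. Then $\big||k|^2-(r/\e)^2\big|\ge\frac12$ for every $k\in\Z^d$. For large $j$ this gives $\operatorname{dist}(\e k,\Ga)\ge\e^2/(5r)>r_0a$. Hence $\Ga_{\e_j}$ is empty.
\end{proof}

\end{document}
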